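\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\rz}{{\mathbb R}}
\newcommand{\gz}{{\mathbb Z}}
\newcommand{\qz}{{\mathbb Q}}
\newcommand{\fz}{{\mathbb F}}
\newcommand{\az}{{\mathbb A}}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arcosh}{arccosh}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
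\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\begin{center}
{\LARGE\bf Arithmetical chaos and the congruence condition\\[2mm]
for Maa\ss\ waveforms}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace*{5mm}

\begin{abstract}
Let $\cO$ be a maximal order in an indefinite rational quaternion division
algebra, and twist the Laplacian of its norm one group by an irreducible
unitary representation $\rho$. We determine for which $\rho$ the spectrum has
the large fluctuations that characterise arithmetical chaos. If $\rho$ is not
a congruence representation, its character cancels over the closed geodesics
of a single length, with a power saving on average over the length. At height
$T$, the number variance is then $O(T^{1-\eta})$ in logarithmic windows for
which every congruence representation has variance at least $T^{1-o(1)}$. The
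main step is a uniform spectral gap for the bundles that compare Hecke
translates of $\rho$.
\end{abstract}

\noindent{\small {\bf Key words:} Maa\ss\ waveforms, Selberg trace formula,
Hecke correspondences, noncongruence subgroups, number variance\\
{\bf AMS subject classifications:} 11F72, 11F06, 20H05, 81Q50}

\section{Introduction}
\label{intro}

The Laplace eigenvalues of arithmetic surfaces fluctuate far more than is
usual for a chaotic system, roughly as much as independent random points. The
customary explanation is the exponential degeneracy of the length spectrum
\cite{BSS,BGGS}, which also underlies the theorems of Luo and Sarnak
\cite{LS} and of Rudnick \cite{Rud}. It cannot be the whole explanation. There
are arithmetic billiards for which a change of boundary conditions leaves all
lengths untouched and yet produces random matrix statistics in numerical
experiments \cite{ASS}. Braun and Haake \cite{BH,Braun} attribute this
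``pseudo-arithmetical'' behaviour to cancellation among the phases of orbits
of equal length. Their evidence for the cancellation is numerical, and we know
of no proof of it.

We study this question for the group $\Ga=\cO^1$ of units of norm one in a
maximal order of an indefinite quaternion division algebra over $\qz$. Bolte
and Johansson \cite{BJ} identified the spectrum of $\Ga$ with that of the
Maa\ss\ newforms on a Hecke congruence group, by comparing Selberg trace
formulae. Now let the waveforms transform by an irreducible unitary
representation $\rho$ of $\Ga$, with character $\chi$. If $\rho$ is trivial on
a congruence subgroup, the Jacquet--Langlands correspondence \cite{JL} still
carries the spectrum over to modular curves. For all other $\rho$ the
theta-lifts vanish, because their kernels are invariant under a congruence
subgroup. The trace formula has the same shape in both cases. It sees $\rho$
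essentially through the sums
\[ m(t,\chi)=\sum_{\{\gamma\}_\Ga,\ \Tr\gamma=t}\ell_0(\gamma)\,\chi(\gamma), \]
where $\ell_0$ denotes the primitive length. Without cancellation these have
size about $t$.

We show that the spectra which can be lifted are precisely those with large
fluctuations. Our first result, Theorem~\ref{main1}, says that for every
noncongruence $\rho$, of finite or infinite image, there is a $\delta>0$ with
\[ \sum_{t\le N}|m(t,\chi)|\ll N^{2-\delta}. \]
Chebotarev theorems for closed geodesics, see e.g.\ \cite{Acosta}, sum over
many lengths. Here the absolute value is taken separately for each length. Our
second result, Theorem~\ref{main2}, concerns the variance of the smoothed
number of spectral parameters in a window of width $1/(\theta\log T)$ at
height $T$. Independent points would give a variance of order $T/\log T$. For
$2\le\theta\le2+\eta$, with some $\eta=\eta(\rho)>0$, the variance is at least
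$T^{1-o(1)}$ if $\rho$ is congruence, and it is $O(T^{1-\eta})$ otherwise. The
lower bound is in the spirit of \cite{LS}; the new assertion is the upper
bound. In particular, passing from a congruence surface to a cover of any
degree with the same congruence closure does not change the variance
asymptotically. We do not reach the random matrix order of magnitude, and we
say nothing on the conjectured simplicity of the spectrum recalled in
\cite{BJ}.

The proof starts from the observation that each Hecke correspondence provides
a virtual representation isospectral to $\rho$. Averaging over the primes up
to a small power of $N$, as in the Tur\'an--Kubilius inequality, gives a class
function with the same sums $m(t,\cdot)$ as $\chi$. Its mean square is small
if the bundles comparing two Hecke translates of $\rho$ have a spectral gap
that does not depend on the primes. This is Theorem~\ref{gapthm}. We show that
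an approximate isomorphism between two translates can be corrected to an exact
one by means of a third, much larger prime. The idea is reminiscent of local
correction in cosystolic expanders \cite{EK}, but is carried out by a
compactness argument. Exact isomorphisms are then controlled by amalgams and
the congruence subgroup property. This is the method of Serre \cite{Thompson}
and Berger \cite{Berger} for Hecke operators on noncongruence modular forms,
with the work of Prasad and Rapinchuk \cite{PR2} replacing the congruence
subgroup property of $SL_2(\gz[1/p])$.

Section~\ref{sec2} contains the notation and the results that we quote. The
spectral gap is established in Section~\ref{sec3}. In Section~\ref{sec4} we
prepare the trace formulae, and Section~\ref{sec5} is devoted to the main
theorems.

\section{Background and notations}
\label{sec2}

Let $\cA$ be an indefinite quaternion division algebra over $\qz$ of
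discriminant $d$, with reduced norm $\nr$ and trace $\Tr$, and let $\cO$ be a
maximal order; see \cite{Vig} for the arithmetic of such orders. We regard
$\Ga=\cO^1$ as a cocompact subgroup of $SL_2(\rz)$ acting on the upper
half-plane $\cH$, and put $\Ga(n)=\Ga\cap(1+n\cO)$. A \emph{multiplier} is a
finite dimensional unitary representation of $\Ga$ that is trivial on $-1$. It
is \emph{congruence} if it is trivial on some $\Ga(n)$.

Let $\pi$ be a finite dimensional unitary representation of a cocompact group
$\Ga'$. A \emph{section} of $\pi$ is a vector valued function on $\cH$ with
$f(\gamma z)=\pi(\gamma)f(z)$ for $\gamma\in\Ga'$. All integrals and norms
refer to the invariant measure of total mass one, so they are unaffected by
passing to a subgroup of finite index. Spaces of linear maps carry the
Hilbert--Schmidt norm. The lowest Laplace eigenvalue on sections is
\[ \la_0(\Ga',\pi)=\min_{f\neq0}\|\nabla f\|^2/\|f\|^2 . \]
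It vanishes exactly when $\pi$ has a fixed vector, and it does not increase on
passing to a subgroup. Inducing $\pi$ to a larger group preserves the
spectrum. Since the heat kernel of $\cH$ is positive, the eigenvalues
$\la_j(\pi)$ satisfy
\begin{equation}
\label{heat}
\sum_je^{-s\la_j(\pi)}\le\dim\pi\,\sum_je^{-s\la_j(1)},\qquad s>0 .
\end{equation}

We shall quote four results. The first two come from the Jacquet--Langlands
correspondence together with the bounds of \cite{Sel,GJ}; for the second see
also \cite{COU}.

\begin{itemize}
\item[(A)] The non-zero eigenvalues of $\Ga(n)\backslash\cH$ are at least
$\frac3{16}$.

\item[(B)] Let $\Ga'$ be a congruence group in $\cA^1$. For large primes $q$,
let $\cS_q$ be the Hecke operator on $L^2(\Ga'\backslash SL_2(\rz))$ belonging
to $\mathrm{diag}(q,q^{-1})\in SL_2(\qz_q)$, normalised by $\cS_q1=1$. As
$q\to\infty$, it converges to the projection onto the constants.

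\item[(C)] Let $I$ be a finite non-empty set of primes not dividing $d$. Every
finite dimensional unitary representation of an $I$-arithmetic subgroup of
$\cA^1$ has finite image.

\item[(D)] Let $S$ be an infinite set of primes not dividing $d$, and let
$\az_S$ be the ring of finite adeles outside $S$. Suppose that $\mathbf
T(\qz)$ is dense in $\mathbf T(\az_S)$ for every maximal $\qz$-torus $\mathbf
T$ of $\cA^1$. Then every $S$-arithmetic subgroup of $\cA^1$ is a congruence
subgroup.
\end{itemize}

Statement (C) is a case of Margulis' superrigidity theorem
\cite[Ch.~VIII]{Mar2}. That theorem says that the representation is virtually
rational, and a non-trivial rational representation is unbounded on the powers
of a hyperbolic element. Statement (D) is due to Prasad and Rapinchuk. The
density hypothesis implies that the centraliser of a regular element of
$\mathbf T(\qz)$ in the $S$-arithmetic completion projects onto a group
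containing $\mathbf T(\az_S)$. By the criterion in \cite[\S3]{PR2} the
congruence kernel is then central, and a central congruence kernel is trivial
for infinite $S$ by \cite{PR1}. The Margulis--Platonov property needed here
holds for quaternion algebras \cite{Mar1}. See \cite{Rap} for a recent
application of this criterion.

For the rest of this section and in Section~\ref{sec3}, $\rho$ is an
irreducible multiplier that is not congruence. Implied constants may depend on
$\Ga$ and $\rho$. Closed subgroups of a unitary group satisfy the descending
chain condition. We can therefore fix a multiple $n_0$ of $6d$ such that all
congruence subgroups of $\Ga(n_0)$ have the same closure under $\rho$. By
Clifford's theorem, the irreducible constituents of $\rho|_{\Ga(n_0)}$ are the
$\Ga$-conjugates of a single non-trivial representation $\tau_0$, of dimension
$D$ say. By the choice of $n_0$, \emph{the representation $\tau_0$ remains
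irreducible and non-trivial on every congruence subgroup of $\Ga(n_0)$}.

From now on the letters $p,p',q$ denote primes not dividing $n_0$. Put
\begin{align*}
\widetilde\La&=\{g\in\cA^\times:\ \nr g>0,\ g\in\cO_l^\times
 \text{ for all primes }l\mid n_0\},\\
\La&=\{g\in\cA^1:\ g\in1+n_0\cO_l\text{ for all primes }l\mid n_0\}.
\end{align*}
Then $\La$ is normal in $\widetilde\La$. Let $\cT_p$ be the tree of maximal
orders of $\cA_p\cong M_2(\qz_p)$. A \emph{vertex} is a family $v=(v_p)$ of
vertices of these trees that agrees with $o=(\cO_p)$ at almost all $p$. Two
vertices are \emph{$p$-neighbours} if they are adjacent at $p$ and equal
elsewhere. We write $\La_{v,u,\dots}$ for the subgroup of $\La$ fixing
$v,u,\dots$, so that $\La_o=\Ga(n_0)$. By strong approximation, $\La$ is dense
in the restricted product of the groups $SL_2(\qz_p)$. All transitivity
statements below follow from this and from the corresponding local facts. For
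example, $SL_2(\gz_p)$ is doubly transitive on the neighbours of $o_p$ and
transitive on the vertices at distance two from $o_p$.

For a representation $\pi$ we write $\pi^g(\gamma)=\pi(g\gamma g^{-1})$. A
\emph{sheet} is a pair $(v,\tau)=(g^{-1}o,\tau_0^g)$ with $g\in\widetilde\La$;
here $\tau$ is a representation of $\La_v$, taken up to equivalence. The
stabiliser of $o$ in $\widetilde\La$ lies in $\qz^\times\Ga$. Thus the sheets
at $g^{-1}o$ are the finitely many constituents of $\rho^g$. A sheet induces a
family of Hilbert spaces $V_{v'}$, $v'\in\La v$, with unitary maps
$\gamma:V_{v'}\to V_{\gamma v'}$ for $\gamma\in\La$, such that $\La_v$ acts on
$V_v$ by $\tau$. Let $(u,\sigma)$ be a second sheet, with family $U$, and let
$\psi$ be a section of the representation $\Hom(U_u,V_v)$ of $\La_{v,u}$. We
extend $\psi$ to all pairs in the $\La$-orbit of $(v,u)$ by
\begin{equation}
\label{extend}
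\psi(\gamma z;\gamma v,\gamma u)=\gamma\,\psi(z)\,\gamma^{-1},
\qquad\gamma\in\La,
\end{equation}
and we often omit $z$ from the notation.

The two sheets form a \emph{link} of type $\{p,p'\}$ if $v$ and $u$ are
adjacent at the two distinct primes $p,p'$ and equal elsewhere. The
\emph{energy} of the link is $\la_0(\La_{v,u},\Hom(U_u,V_v))$. Up to
conjugation by $\widetilde\La$ there are finitely many links of each type. We
also put
\[ e(q)=\la_0\bigl(\La_{v,v'},\Hom(V_{v'},V_v)\bigr), \]
where $v'$ is at distance two from $v$ at $q$ and equal to $v$ elsewhere. This
number depends neither on $v'$ nor on the sheet.

Finally, we choose $g_p\in\cO$ with $\nr g_p=p$. Then $g_po$ and $g_p^{-1}o$
are $p$-neighbours of $o$, and $\Ga_p=\Ga\cap g_p^{-1}\Ga g_p$ is the
stabiliser of the latter in $\Ga$.

\section{Auxiliary results}
\label{sec3}

Let $(v,\tau)$ be a sheet. We call a group $\La_{v,u_1,\dots,u_k}$
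\emph{admissible} if there are three primes outside which all $u_i$ agree with
$v$, and at which they have distance at most two from $v$. For a section $h$
of $\End(V_v)$ we put $c(h)=D^{-1}\int\tr h$. The first lemma uses the
multiplicity argument of Sarnak and Xue \cite{SX}.

\begin{lemma}
\label{poincare}
Uniformly for all sheets and admissible groups, Lipschitz sections $h$ of
$\End(V_v)$ satisfy $\|h-c(h)\|\ll\|\nabla h\|$.
\end{lemma}

\begin{proof}
After conjugating, we may take $(v,\tau)=(o,\tau_0)$ and replace the group by
$\Ga(n_0n)$, where $n$ is a product of squares of at most three distinct
primes. By Schur's lemma the kernel of the Laplacian consists of the scalars.
We have to bound a positive eigenvalue $\la$ from below.

The group $\Ga(n_0)/\Ga(n_0n)\cong\prod_{p|n}SL_2(\gz/p^2)$ acts on the
eigenspace. Choose an irreducible subrepresentation, and remove from $n$ the
primes whose factors act trivially on it. Non-trivial representations of
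$SL_2(\gz/p^2)$ have dimension at least $(p-1)/2$. Hence $\la$ has
multiplicity at least $\sqrt n/27$ on $\Ga(n_0n)$.

The scalar heat trace of $\Ga(n_0n)$ at time $1$ is $O(n^3)$. By (A), at time
$s\ge1$ it is at most $1+O(n^3e^{-3(s-1)/16})$. With $s=1+16\log n$,
inequality (\ref{heat}) gives
\[ n^{1/2-16\la}e^{-\la}\ll1 . \]
So either $\la\ge\frac1{64}$ or $n$ is bounded. In the second case only
finitely many compact surfaces occur.
\end{proof}

An \emph{$\ve$-isomorphism} is a Lipschitz section $\psi$ of $\Hom(U_u,V_v)$
with three properties: its operator norm is everywhere at most one,
$\|\nabla\psi\|\le\ve$, and its pointwise distance from the set of unitary
maps has $L^2$-norm at most $\ve$. Adjoints and the translates (\ref{extend})
of $\ve$-isomorphisms are $\ve$-isomorphisms. A product of boundedly many of
them is an $O(\ve)$-isomorphism.

\begin{lemma}
\label{almost}
Over an admissible group the following statements hold.
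\begin{itemize}
\item[(i)] If $h$ is an $\ve$-isomorphism in $\End(V_v)$, then
$|c(h)|\ge1-O(\ve)$.
\item[(ii)] If the lowest eigenvalue of $\Hom(U_u,V_v)$ is at most $\ve^2$,
then this bundle has an $O(\ve)$-isomorphism.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\|h\|^2=D|c(h)|^2+\|h-c(h)\|^2$. In (i), $\|h\|\ge\sqrt D-\ve$, so
the claim follows from Lemma~\ref{poincare}.

For (ii), let $\psi$ be a lowest eigensection with $\|\psi\|^2=D$, and put
$h=(\psi\psi^*)^{1/2}$. The map $\psi\mapsto h$ is $\sqrt2$-Lipschitz in the
Hilbert--Schmidt norm \cite{AY}, so $\|\nabla h\|\ll\ve$. As $\|h\|^2=D$ and
$c(h)\ge0$, Lemma~\ref{poincare} gives $\|h-1\|\ll\ve$. By the polar
decomposition, $\psi$ is at distance $O(\ve)$ from the unitary maps. Now
replace $\psi(z)$ by the nearest point of the convex set of contractions. This
operation is $1$-Lipschitz, fixes the unitary maps, and commutes with unitary
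multiplication on either side.
\end{proof}

\begin{lemma}
\label{square}
If $\ve$ is sufficiently small and some link of type $\{p,p'\}$ has energy at
most $\ve^2$, then $e(p)\ll\ve^2$.
\end{lemma}

\begin{proof}
Let $\psi$ be an $O(\ve)$-isomorphism for the link $(v,\tau),(u,\sigma)$. Let
$w$ be the vertex that is a $p$-neighbour of $v$ and a $p'$-neighbour of $u$.
Choose a $p$-neighbour $v'\ne v$ of $w$, and let $u_0,\dots,u_{p'}$ be the
$p'$-neighbours of $w$. All pairs $(v,u_i)$ and $(v',u_i)$ lie in the orbit of
$(v,u)$. Put
\[ \alpha_i=\psi(v,u_i)\,\psi(v',u_i)^*,\qquad
\alpha=\frac1{p'+1}\sum_i\alpha_i . \]
Then $\alpha$ is a section of $\Hom(V_{v'},V_v)$ for $\La_{v,v'}$, and
$\|\nabla\alpha\|\ll\ve$. Moreover,
\[ \|\alpha\|^2=\frac{D}{(p'+1)^2}\sum_{i,j}c(\alpha_i\alpha_j^*). \]
The diagonal terms lie in $[0,1]$. Since $\La_{v,v'}$ is doubly transitive on
the $u_i$, all other terms have a common value $c$, which must be real. From
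$\|\alpha\|^2\ge0$ we get $c\ge-1/p'\ge-\frac15$, while
Lemma~\ref{almost}(i) gives $|c|\ge1-O(\ve)$. Hence $c\ge1-O(\ve)$ and
$\|\alpha\|^2\ge D/2$.
\end{proof}

The next proposition is the central step. It turns approximate isomorphisms
into exact ones.

\begin{prop}
\label{dichotomy}
There is a $c_0>0$ such that the energy of every link is either zero or at
least $c_0$.
\end{prop}

\begin{proof}
Suppose that there are links whose energies are positive and tend to zero.
Their types involve arbitrarily large primes. By Lemma~\ref{square} there is a
sequence of primes $q\to\infty$ with $e(q)\to0$. Fix one link
$(v,\tau),(u,\sigma)$ of positive energy at most $\ve^2$, where $\ve$ is small
in terms of $\rho$. Let $\psi$ be an $O(\ve)$-isomorphism for it. We shall
show that the energy of this link vanishes, which is a contradiction.

Let $Y=\La_{v,u}\backslash SL_2(\rz)$, and let $\cL$ be the Hilbert space of
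square integrable $\La_{v,u}$-equivariant functions
$f:SL_2(\rz)\to\Hom(U_u,V_v)$. We extend these as in (\ref{extend}). The group
$SL_2(\rz)$ acts unitarily on $\cL$ by right translations $R(b)$. We regard
$\psi$ as the element $g\mapsto\psi(gi)$ of $\cL$.

Take a large $q$ in our sequence, so that $v_q=u_q$. Let $x$ run through the
$q(q+1)$ vertices of $\cT_q$ at distance two from $v_q$. Let $v^x,u^x$ arise
from $v,u$ by replacing the $q$-component with $x$. The pair $(v^x,u^x)$ is in
the $\La$-orbit of $(v,u)$, and $\La_{v,u}$ permutes the $x$ transitively.
Lemma~\ref{almost}(ii) provides $O(\sqrt{e(q)})$-isomorphisms $\alpha(v,v^x)$
and $\beta(u,u^x)$ for the families $V$ and $U$. Define an operator on $\cL$
by
\[ (B_qf)(g)=\frac1{q(q+1)}\sum_x
\alpha(gi;v,v^x)\,f(g;v^x,u^x)\,\beta(gi;u,u^x)^* . \]
As $\alpha$ and $\beta$ are contractions, $|B_qf|\le\cS_q|f|$ pointwise on
$Y$. In particular $\|B_q\|\le1$, and along a subsequence $B_q$ has a limit
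$B$ in the weak operator topology. We establish three properties of $B$.

First, $B$ is compact. Indeed, (B) gives
\[ |\langle Bf,f'\rangle|\le\lim_q\bigl\langle\cS_q|f|,|f'|\bigr\rangle
=\|f\|_{L^1}\|f'\|_{L^1}. \]
So $B$ maps $L^2$ boundedly into $L^\infty$. Since $Y$ has finite measure, $B$
is a Hilbert--Schmidt operator.

Secondly, $B$ commutes with every $R(b)$. The functions $R(b)B_qf$ and
$B_qR(b)f$ differ only in that $\alpha$ and $\beta$ are evaluated at $gbi$ in
the first and at $gi$ in the second. Integrating along the geodesic between
these points, we obtain for bounded $f$
\[ \|R(b)B_qf-B_qR(b)f\|\le\|f\|_\infty\dist(i,bi)\,
\bigl(\|\nabla\alpha\|+\|\nabla\beta\|\bigr). \]
The right-hand side tends to zero because $e(q)\to0$.

Thirdly, $B\ne0$. By transitivity on the $x$, we have
$\langle B_q\psi,\psi\rangle=D\,c(h)$, where for any one $x$
\[ h=\alpha(v,v^x)\,\psi(v^x,u^x)\,\beta(u,u^x)^*\,\psi(v,u)^* . \]
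For large $q$ this is an $O(\ve)$-isomorphism in $\End(V_v)$ over the
admissible group $\La_{v,u,v^x,u^x}$. Lemma~\ref{almost}(i) gives
$|\langle B_q\psi,\psi\rangle|\ge D/2$, and this inequality passes to the
limit.

It follows that $B^*B$ has a positive eigenvalue. Its eigenspace is a finite
dimensional unitary representation of $SL_2(\rz)$, and is therefore trivial.
Thus $\cL$ contains a non-zero constant function. This is a fixed vector of
$\La_{v,u}$ in $\Hom(U_u,V_v)$, so the link has energy zero.
\end{proof}

It remains to show that links of energy zero avoid many primes.

\begin{lemma}
\label{glue}
Let $I$ be a finite set of at least two primes $\ge5$, and let
$H\to\prod_{p\in I}SL_2(\fz_p)$ be a surjective homomorphism with kernel
$H_0$. For $p\in I$, let $H_p$ consist of the elements whose $p$-component
lies in a given Borel subgroup. Let $\tau_p$ be unitary representations of the
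$H_p$ on one finite dimensional space, which are irreducible on $H_0$ and
agree on the intersections $H_p\cap H_{p'}$. Then they extend to a unitary
representation of $H$.
\end{lemma}

\begin{proof}
The $H_p$ generate $H$, so the class of the common restriction to $H_0$ is
$H$-invariant. The groups $SL_2(\fz_p)$ are perfect with trivial Schur
multiplier, and so is their product. The restriction therefore extends to a
unitary representation $\tau$ of $H$. By Schur's lemma $\tau_p=\kappa_p\tau$
on $H_p$, for a character $\kappa_p$ of $H_p/H_0$. The other factors being
perfect, $\kappa_p$ depends only on the $p$-component. Now
$\kappa_p=\kappa_{p'}$ on $H_p\cap H_{p'}$ forces both characters to be
trivial.
\end{proof}

\begin{prop}
\label{exceptional}
Let $S$ be the set of primes that occur in the type of a link of energy zero.
Then the upper natural density of $S$ in the primes is less than one.
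\end{prop}

\begin{proof}
Let $(v,\tau),(u,\sigma)$ be a link of type $\{p,p'\}$ and energy zero. Both
representations are irreducible on $\La_{v,u}$, so we may identify their
spaces in such a way that they agree on this group. Take $w$ as in the proof
of Lemma~\ref{square}. Applying Lemma~\ref{glue} to $\La_w$ and its subgroups
$\La_{w,v}$ and $\La_{w,u}$, we get a representation of $\La_w$ that agrees
with $\tau$ on $\La_{w,v}$. After conjugation this gives, for each $p\in S$, a
$p$-neighbour $o^p$ of $o$ and a representation $\tau_{\{p\}}$ of $\La_{o^p}$
that agrees with $\tau_0$ on $\La_{o,o^p}$.

For finite $I\subset S$, let $o^I$ be the vertex that agrees with $o^p$ at
each $p\in I$ and with $o$ elsewhere. Put $\tau_\emptyset=\tau_0$. By
induction on $|I|$ we construct a representation $\tau_I$ of $\La_{o^I}$ that
agrees, for each $p\in I$, with $\tau_{I\setminus\{p\}}$ on their common
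domain. For $|I|\ge2$ we apply Lemma~\ref{glue} to $H=\La_{o^I}$ and the
stabilisers $H_p\subset H$ of the vertices $o^{I\setminus\{p\}}$. The group
$H_p\cap H_{p'}$ fixes $o^{I\setminus\{p,p'\}}$, so the two given
representations agree on it. The kernel $H_0$ fixes every $o^J$ with
$J\subset I$. It is thus a congruence subgroup of $\La_o$ on which they all
equal $\tau_0$, and so they are irreducible on it.

Let $\La[I]$ be the subgroup of $\La$ fixing $o_q$ for all $q\notin I$. It
acts on the simply connected complex $\prod_{p\in I}\cT_p$, and the cube with
vertices $o^J$, $J\subset I$, is a strict fundamental domain. Hence $\La[I]$
is the direct limit of the stabilisers of the faces of this cube
\cite[II.12.21]{BrH}. The $\tau_J$ therefore combine to a representation of
$\La[I]$. Letting $I$ grow, we obtain a unitary representation $\tilde\tau$ of
the $S$-arithmetic group $\La[S]=\bigcup_I\La[I]$ that extends $\tau_0$.

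By (C), the kernel $M$ of $\tilde\tau$ in $\La[I]$ has finite index if
$I\neq\emptyset$. The group $\prod_{p\in I}SL_2(\qz_p)$ has no proper subgroup
of finite index, so $M$ is dense in it and $\La[I]=M\La_o$. Consequently, if
$S$ is not empty, $\tilde\tau(\La[S])=\tau_0(\La_o)$ is finite.

Now suppose that $S$ has upper density one. We verify the hypothesis of (D). A
maximal torus $\mathbf T$ is the norm one group of a quadratic field $E$. If
$\mathbf T(\qz)$ were not dense in $\mathbf T(\az_S)$, some non-trivial
character of $\mathbf T(\az_S)$ would be trivial on it. Composing it with the
surjection $y\mapsto y/\bar y$ gives a non-trivial idele class character of
$E$ that is trivial at infinity and at all primes above $S$. Such a character
has finite order. By Chebotarev's theorem, it is non-trivial above a set of
rational primes of positive lower density, which is impossible. So (D) applies
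and shows that $\ker\tilde\tau$ is a congruence subgroup of $\La[S]$. But
$\tau_0$ is non-trivial on every congruence subgroup of $\La_o$, a
contradiction.
\end{proof}

\begin{theorem}
\label{gapthm}
Let $\rho$ be an irreducible multiplier that is not congruence. There are a
set $\cP$ of primes of positive lower density and a constant $c_0>0$ such that
for all distinct $p,p'\in\cP$
\[ \la_0\bigl(\Ga_p\cap\Ga_{p'},\ \rho^{g_p}\otimes\overline{\rho^{g_{p'}}}
\bigr)\ge c_0 . \]
\end{theorem}

\begin{proof}
Let $\cP$ consist of the primes $p\nmid n_0$ outside $S$. Put $v=g_p^{-1}o$
and $u=g_{p'}^{-1}o$. The group $\La_{v,u}$ fixes $o$, so it is contained in
$\Ga_p\cap\Ga_{p'}$. On it, the representation in question is a direct sum of
the representations attached to links of type $\{p,p'\}$. Their energies are
non-zero, hence at least $c_0$ by Proposition~\ref{dichotomy}.
\end{proof}

\section{Trace formulae}
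\label{sec4}

Let $\Ga'\subset\Ga$ be a subgroup of finite index containing $-1$. For a
class function $\Psi$ on $\Ga'$ and an integer $t\ge3$, put
\[ m_{\Ga'}(t,\Psi)=\sum_{\{\gamma\}_{\Ga'},\ \Tr\gamma=t}
\ell_0(\gamma)\,\Psi(\gamma),\qquad \ell_t=2\arcosh\tfrac t2 , \]
where $\ell_0(\gamma)$ is the length of the primitive element of $\Ga'$
underlying $\gamma$. We omit the subscript when $\Ga'=\Ga$. Eichler's formula
for optimal embeddings, see \cite[\S3]{BJ}, and the class number formula give
\begin{equation}
\label{trivial}
m(t,1)\ll_\ve t^{1+\ve}.
\end{equation}

Let $h$ be an even function whose Fourier transform
$\hat h(u)=\frac1{2\pi}\int h(r)e^{-iru}\,dr$ is smooth and compactly
supported. For a multiplier $\pi$ with character $\chi_\pi$ and eigenvalues
$\frac14+r_j^2$, the Selberg trace formula \cite{Hej} reads
\begin{equation}
\label{STF}
\sum_jh(r_j)=\frac{A\dim\pi}{4\pi}\int_\rz h(r)\,r\tanh(\pi r)\,dr
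+E(h)+\sum_{t\ge3}\frac{m(t,\chi_\pi)}{\sqrt{t^2-4}}\,\hat h(\ell_t).
\end{equation}
Here $A$ is the area of $\Ga\backslash\cH$. The elliptic contribution
satisfies $E(h)\ll\dim\pi\int|h(r)|e^{-|r|}\,dr$.

Fix a non-negative $w\in C_c^\infty(\rz)$ with $w\ge1$ on $[-1,2]$, and put
\[ M_N(\Psi)=\sum_{t\ge3}w(\ell_t-2\log N)\,m(t,\Psi). \]
For large $N$, the weight is supported on $t\asymp N$ and is at least one for
$N<t\le2N$.

\begin{prop}
\label{count}
Let $0<c\le\frac14$, and let $\pi$ be a multiplier without eigenvalues in
$(0,c)$. Then, uniformly in $\pi$,
\[ M_N(\chi_\pi)=\kappa\,\dim(\pi^\Ga)\,N^2+O(\dim\pi\cdot N^{2-2c}),
\qquad\kappa=\int w(u)e^u\,du . \]
\end{prop}

\begin{proof}
For large $N$, apply (\ref{STF}) with
$\hat h(u)=2\sinh(|u|/2)\,w(|u|-2\log N)$. The hyperbolic term is then
$M_N(\chi_\pi)$. Each zero eigenvalue contributes $h(i/2)=\kappa N^2+O(1)$. An
eigenvalue $s(1-s)\ge c$ with $s>\frac12$ has $s\le1-c$, and contributes
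$O(N^{2-2c})$. For real $r$, integration by parts gives
$h(r)\ll N(1+|r|)^{-4}$. By (\ref{heat}) there are $O((1+R)\dim\pi)$
eigenvalues up to $R$. So the remaining eigenvalues, the identity term and the
elliptic term contribute $O(N\dim\pi)$.
\end{proof}

We now bring in the Hecke correspondences. Let $\rho$ be as in
Section~\ref{sec3}, with character $\chi$. Denote by $T_p\chi$ the character
of $\Ind_{\Ga_p}^\Ga\rho^{g_p}$, and by $F_p(\gamma)$ the number of
$p$-neighbours of $o$ fixed by $\gamma$. Then $|T_p\chi|\le\chi(1)F_p$, and
$F_p-1$ is the irreducible Steinberg character of $SL_2(\fz_p)$.

\begin{prop}
\label{hecke}
For all $t\ge3$ we have $m(t,\chi)=m\bigl(t,\ T_p\chi-(F_p-1)\chi\bigr)$.
\end{prop}

\begin{proof}
Induction preserves the spectrum, and it preserves the hyperbolic terms of the
trace formula: $m(t,\Ind_{\Ga'}^\Ga\Psi)=m_{\Ga'}(t,\Psi)$. Conjugation by
$g_p$ preserves traces and lengths. It takes $\Ga_p$ to the stabiliser
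$\Ga_p'$ of $g_po$ in $\Ga$, and $\Ind_{\Ga_p'}^\Ga1=F_p$. Therefore
\[ m(t,T_p\chi)=m_{\Ga_p}(t,\chi^{g_p})=m_{\Ga_p'}(t,\chi)=m(t,F_p\chi).
\qedhere \]
\end{proof}

For congruence multipliers the sums $m(t,\chi)$ do not cancel.

\begin{prop}
\label{lower}
If $\chi$ is the character of a non-zero congruence multiplier, then for large
$N$
\[ \sum_tw(\ell_t-2\log N)\,|m(t,\chi)|^2\gg N^3 . \]
\end{prop}

\begin{proof}
Choose $n>1$ such that the multiplier is trivial on $\Ga(n)$. We regard $\chi$
as a locally constant function on $K=\prod_{l|n}\cO_l^1$. Let $\phi_j(t)$
equal $e^{2\pi it/n^j}$ if $t\equiv2\bmod n^3$, and zero otherwise.

The only critical points of $\Tr$ on $\cO_l^1$ are $\pm1$, and the congruence
condition excludes $-1$. The critical point $1$ is non-degenerate, since the
Hessian is a multiple of the norm form on pure quaternions. Stationary phase
over $\qz_l$ \cite{Heifetz} therefore shows that, for large $j$, the integral
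$\int_K\chi(k)\phi_j(\Tr k)\,dk$ equals $\chi(1)$ times a product of non-zero
Gauss integrals.

Fix such a $j$ and put $\phi(t)=\phi_j(t)+\phi_j(-t)$. The function
$\chi\cdot(\phi\circ\Tr)$ is a class function on a congruence quotient. It is
invariant under $-1$ and has non-zero mean. Expanding it into characters and
using Proposition~\ref{count} with (A), we find
\[ \Bigl|\sum_tw(\ell_t-2\log N)\,\phi(t)\,m(t,\chi)\Bigr|\gg N^2 . \]
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{Main theorems}
\label{sec5}

\begin{theorem}
\label{main1}
Let $\cO$ be a maximal order in an indefinite rational quaternion division
algebra. Let $\rho$ be a multiplier for $\cO^1$ without congruence
constituents, and let $\chi$ be its character. Then there is a $\delta\in(0,1)$
such that
\[ \sum_{3\le t\le N}|m(t,\chi)|\ll N^{2-\delta}\qquad\text{and}\qquad
\sum_{3\le t\le N}|m(t,\chi)|^2\ll N^{3-\delta}. \]
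\end{theorem}

\begin{proof}
We may assume that $\rho$ is irreducible and $N$ is large. Take $\cP$ and
$c_0$ from Theorem~\ref{gapthm}, and put $c=\min(c_0,\frac3{16})$ and
$P=N^{2c/3}$. Let $p$ run through the $R\gg P/\log P$ primes of $\cP$ up to
$P$, and define
\[ \Psi_1=\frac1R\sum_pT_p\chi,\qquad\Psi_2=\frac1R\sum_p(F_p-1). \]
By Proposition~\ref{hecke}, $m(t,\chi)=m(t,\Psi_1-\chi\Psi_2)$ for all $t$. We
apply the Cauchy--Schwarz inequality to the sum over all conjugacy classes.
Since $M_N(1)\ll N^2$, this gives
\begin{equation}
\label{CS}
\Bigl(\sum_{N<t\le2N}|m(t,\chi)|\Bigr)^2\ll
N^2\bigl(M_N(|\Psi_1|^2)+M_N(|\Psi_2|^2)\bigr).
\end{equation}

Let $p\ne p'$. As $\Ga=\Ga_p\Ga_{p'}$, Mackey's formula shows that
$T_p\chi\cdot\overline{T_{p'}\chi}$ is the character of the representation
induced from $\rho^{g_p}\otimes\overline{\rho^{g_{p'}}}$ on
$\Ga_p\cap\Ga_{p'}$. It has dimension $O(P^2)$, and by Theorem~\ref{gapthm} it
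has no eigenvalue in $[0,c)$. The product $(F_p-1)(F_{p'}-1)$ is the character
of a congruence multiplier of dimension $pp'$ without fixed vectors. By (A) it
has no eigenvalue in $[0,c)$ either. Proposition~\ref{count} bounds $M_N$ of
both products by $O(P^2N^{2-2c})$.

The terms with $p=p'$ are pointwise $O(F_p^2+1)$. The congruence
representation with character $F_p^2$ has a two dimensional space of fixed
vectors, so these terms have $M_N\ll N^2+P^2N^{2-2c}$. Altogether,
\[ M_N(|\Psi_1|^2)+M_N(|\Psi_2|^2)\ll\frac{N^2}R+P^2N^{2-2c}
\ll N^{2-2c/3}\log N . \]
Hence (\ref{CS}) yields
$\sum_{N<t\le2N}|m(t,\chi)|\ll N^{2-c/3}\sqrt{\log N}$. Dyadic summation and
(\ref{trivial}) give both assertions with $\delta=c/4$.
\end{proof}

We turn to the spectrum. Fix a function $f$ such that $\hat f$ is smooth,
even, positive on $(-1,1)$ and zero elsewhere. For a multiplier $\rho$ with
spectral parameters $r_j$, the statistic
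\[ \cN_\rho(r,L)=\sum_j\bigl(f(L(r_j-r))+f(L(r_j+r))\bigr) \]
counts the $r_j$ in a window of width $1/L$ around $r$. Let
$\overline\cN_\rho(r,L)$ be the corresponding identity term in (\ref{STF}).
The number variance is
\[ \Sigma_\rho^2(T,L)=\frac1T\int_T^{2T}
\bigl|\cN_\rho(r,L)-\overline\cN_\rho(r,L)\bigr|^2\,dr . \]
For a Poisson process with the Weyl density, the expected order of this
quantity is $T/L$.

\begin{theorem}
\label{main2}
Let $\rho$ be a multiplier for $\cO^1$. Fix $\theta>0$, put $L=\theta\log T$
and $Y=\min(T,T^{\theta/2})$, and let $T\to\infty$.
\begin{itemize}
\item[(i)] If $\rho$ has a congruence constituent, then
$\Sigma^2_\rho(T,L)\gg_\ve Y^{1-\ve}$ for every $\ve>0$.
\item[(ii)] If $\rho$ has no congruence constituent, there is an
$\eta=\eta(\rho)>0$ such that $\Sigma^2_\rho(T,L)\ll Y^{1-\eta}$ whenever
$\theta\le2+\eta$.
\end{itemize}
\end{theorem}

\begin{proof}
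For $T\le r\le2T$, the trace formula gives
\begin{equation}
\label{osc}
\cN_\rho(r,L)-\overline\cN_\rho(r,L)=\sum_{t\ge3}a_t\cos(r\ell_t)+O(T^{-1}),
\qquad a_t=\frac{2\,m(t,\chi)\,\hat f(\ell_t/L)}{L\sqrt{t^2-4}}.
\end{equation}
Only $t\le N=2\cosh(L/2)\ll T^{\theta/2}$ occur, and
$\ell_{t+1}-\ell_t\asymp1/t$.

In case (ii), Theorem~\ref{main1} gives $\sum_t|a_t|^2\ll N^{1-\delta}$. The
mean value theorem of Montgomery and Vaughan \cite{MV} then yields
\[ \Sigma^2_\rho(T,L)\ll(1+N/T)\,N^{1-\delta}. \]
This is $O(Y^{1-\delta})$ for $\theta\le2$, and $O(T^{1+\eta-\delta})$ for
$2\le\theta\le2+\eta$. We may take $\eta=\delta/2$.

In case (i), let $0<\ve<1$ and $X=Y^{1-\ve}$. Let $J$ be the set of $t$ with
$w(\ell_t-2\log X)\neq0$. For $t\in J$ and large $T$ we have
$\ell_t/L\le1-\ve/2$, and so $\hat f(\ell_t/L)\gg_\ve1$. Apply
Proposition~\ref{lower} to the congruence part of $\rho$ and
Theorem~\ref{main1} to its complement. This gives
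\[ \sum_{t\in J}|a_t|^2\gg X/L^2 . \]
Choose a non-negative $W\in C_c^\infty(1,2)$ of integral one, and use the
inner product defined by the measure $W(r/T)\,dr/T$. For $t\in J$ and
$t'\ne t$ we have $T|\ell_t\pm\ell_{t'}|\gg T^\ve$. Up to errors smaller than
any power of $T$, the function $\cos(r\ell_t)$ therefore has squared norm
$\frac12$ and is orthogonal to all other cosines in (\ref{osc}). As
$\sum_t|a_t|\le T^{O(1)}$, pairing (\ref{osc}) with
$\sum_{t\in J}a_t\cos(r\ell_t)$ and applying the Cauchy--Schwarz inequality
gives $\Sigma^2_\rho(T,L)\gg X/L^2\gg Y^{1-2\ve}$.
\end{proof}

For a subgroup $\Ga'\subset\Ga$ of finite index containing $-1$, let
$\Ga^c=\bigcap_n\Ga'\Ga(n)$ be its congruence closure. We write
$\Sigma^2_{\Ga'}$ for the number variance of the untwisted Laplacian on
$\Ga'\backslash\cH$.

\begin{cor}
\label{cover}
There are $\delta,\eta>0$, depending on $\Ga'$, such that
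\[ \sum_{3\le t\le N}\bigl|m_{\Ga'}(t,1)-m_{\Ga^c}(t,1)\bigr|\ll
N^{2-\delta}, \]
and such that for every $0<\theta\le2+\eta$
\[ \lim_{T\to\infty}\frac{\Sigma^2_{\Ga'}(T,\theta\log T)}
{\Sigma^2_{\Ga^c}(T,\theta\log T)}=1 . \]
\end{cor}

\begin{proof}
The vectors of $\Ind_{\Ga'}^\Ga1$ fixed by $\Ga(n)$ form the representation
$\Ind_{\Ga'\Ga(n)}^\Ga1$. Hence
$\Ind_{\Ga'}^\Ga1=\Ind_{\Ga^c}^\Ga1\oplus\rho$, where $\rho$ has no congruence
constituent. The first claim is Theorem~\ref{main1}. For the second,
$\cN-\overline\cN$ is additive in the multiplier, and
$\Sigma^2_\rho=o(\Sigma^2_{\Ga^c})$ by Theorem~\ref{main2}.
\end{proof}

If the additional eigenvalues of $\Ga'$ behaved like independent points, they
would contribute a variance of order $T/\log T$. For $2\le\theta\le2+\eta$
they contribute a power of $T$ less, however large the index $[\Ga^c:\Ga']$
may be.

We close with the limitations of these results. The exponent $\delta$ is not
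effective, because Proposition~\ref{dichotomy} is proved by contradiction. It
must also depend on $\rho$. If $\Ga\backslash\cH$ has positive genus, a
character of infinite order close to the trivial one has a lowest eigenvalue
$s(1-s)$ with $s$ close to $1$, and the proof of Proposition~\ref{count} then
gives $M_N(\chi)\gg N^{2s}$. Finally, the billiard studied in \cite{BH} is
defined over $\qz(\sqrt2)$ and involves reflections, so it is not itself among
the cases treated here.

\end{document}
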